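\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\bD}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\W}{\mathcal W}
\newcommand{\fP}{\mathfrak P}
\newcommand{\la}{\lambda}
\newcommand{\ti}{[t^{-1}]}
\newcommand{\wt}{\widetilde}
\newcommand{\ovl}{\overline}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ch}{Ch}
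\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Localization for symplectic resolutions]
{The Beilinson--Bernstein Theorem for an Arbitrary Conical Symplectic Resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a conical symplectic resolution, for instance the cotangent bundle of a
flag manifold. Each $\la\in H^2(Y,\C)$ determines a quantization of $Y$ and an algebra
$\DD_\la$ of global sections.

We prove that, whenever $\re\la$ is nef, modules over the quantization have no higher
cohomology. For such $\la$, taking global sections is an equivalence onto the
finitely generated $\DD_\la$-modules exactly when $\DD_\la$ has finite global
dimension. So the Beilinson--Bernstein theorem holds on every $Y$, with the nef
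cone as the dominant chamber.

We also prove that $\DD_\la$ is a simple ring when $\re\la=0$. The case $\la=0$ is the
conjecture of Losev, Mason-Brown and Matvieievskyi on canonical quantizations, for all
cones that admit a symplectic resolution.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec_intro}

The localization problem for a conical symplectic resolution $\pi:Y\to X$ is to decide
when the representations of a quantization of the cone $X$ are the same thing as
sheaves on $Y$. The graded quantizations of $Y$ are indexed by classes
$\la\in H^2(Y,\C)$. Each has an algebra $\DD_\la$ of global sections, which quantizes
the algebra $\RR$ of regular functions on $Y$, and a global sections functor $\Gamma$
from its modules to $\DD_\la$-modules. One wants to know for which $\la$ this functor is
exact, and for which it is an equivalence.

The model case is $Y=T^*(G/P)$. Here $\DD_\la$ is an algebra of twisted differential
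operators, and $\la=0$ is the twist by half-forms. For the full flag manifold, Beilinson
and Bernstein \cite{BB} proved that $\Gamma$ is exact if $\la$ is dominant, and an
equivalence if $\la$ is also regular. The vertex $\la=0$ of the dominant chamber has a
special feature. In her work on equivariant star products, Brylinski \cite{Br} showed
that $\DD_0$ is a simple ring when $\RR$ is generated by the momentum functions.
She deduced this from the unitarity of $\DD_0$ as a Harish-Chandra module.

Both arguments need the group $G$, and a general $Y$ may have no Hamiltonian symmetry
at all. Localization theorems have been found for particular families: Hilbert schemes
\cite{KR}, hypertoric varieties \cite{BKu}, and quiver varieties of finite or affine
type $A$ \cite{Lo21}. There are criteria for exactness when $Y$ is presented as a
Hamiltonian reduction \cite{MN16}, or carries a tilting generator with a summand of
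rank one \cite{Lo21}. For arbitrary $Y$, Braden, Proudfoot and Webster \cite{BPW} proved
that $\Gamma$ becomes an equivalence after $\la$ is moved far enough in an ample
direction, with no bound on how far. As for simplicity, Losev, Mason-Brown and
Matvieievskyi \cite{LMM} conjectured that the \emph{canonical quantization} $\DD_0$ of
every conical symplectic singularity is simple. For covers of nilpotent orbits this is
the maximality of unipotent ideals, proved in \cite{LMM} and \cite{MM}.

We treat all $Y$ at once. Theorem \ref{thm:main} says that $\Gamma$ is exact whenever
$\re\la$ is nef, and that it is then an equivalence if and only if $\DD_\la$ has finite
global dimension. It gives an explicit translate of the nef cone on which the
equivalence holds. It also says that $\DD_\la$ is simple when $\re\la=0$. Every
quantization of $\RR$ has a parameter with nef real part on some resolution of $X$. So
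every quantization of finite global dimension localizes (Corollary \ref{cor:all}).

The proof has three steps. The first is commutative (\S\ref{sec_pos}). We show that a
top-dimensional subscheme of a fiber of $\pi$ has a Hilbert polynomial whose second
coefficient is positive, however singular or non-reduced the subscheme may be. We use
the Frobenius map, much as Roberts does for Dutta multiplicities \cite{Ro}.
An inequality of this kind for the normalization of a single component underlies
Kawamata's bound on extremal rays \cite{Kaw}.

In the second step (\S\ref{sec_ideals}) we apply this to subschemes cut out by two-sided
ideals. For these, the Riemann--Roch theorem of Bressler, Nest and Tsygan \cite{BNT}
computes the same coefficient as the degree of $\la$ on an effective curve. This rules
out cohomology in the top degree allowed by the fibers of $\pi$.

In the third step (\S\ref{sec_flop}) we show that, for the quantized line bundles which
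generate all modules, the higher cohomology must reach that top degree at a generic point
of its support. For this we deform $Y$ and pass to the resolution whose ample cone is
opposite to that of $Y$. Comparing quantized line bundles across a flop is the idea
behind the wall-crossing bimodules of \cite{BPW} and \cite{BL}.

We obtain simplicity without constructing an inner product. We do not prove the analog
of the positivity in \cite{Br}, which is part of the theory of short star products
\cite{ES}. Nor do we treat cones with no symplectic resolution.

\section{Conical symplectic resolutions}
\label{sec_res}

Let $Y$ be a smooth connected complex variety of dimension $2n$ with an algebraic
symplectic form $\omega$. Put $\RR=\OO(Y)$ and $X=\Spec\RR$. We assume that
$\pi:Y\to X$ is a projective birational morphism of varieties. We also assume that
$\C^*$ acts on $Y$ so that $\RR=\oplus_{d\ge0}\RR^d$ with $\RR^0=\C$, and $\omega$
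has weight $m>0$. Then $Y$ is a \emph{conical symplectic resolution}.

A class in $H^2(Y,\R)$ is \emph{nef} if it has non-negative degree on every complete
curve in $Y$. We fix an ample $\C^*$-equivariant line bundle $L$ on $Y$ and put
$\ell=c_1(L)$.

The variety $X$ is normal and Gorenstein, and the canonical bundles of $X$ and $Y$ are
trivial. We have $R\pi_*\OO_Y=\OO_X$, and nef line bundles on $Y$ have no higher
cohomology. For a vector bundle $E$ on $Y$, Grothendieck duality reads
\begin{equation}\label{eq:GD}
R\mathcal Hom(R\pi_*E,\OO_X)=R\pi_*(E^\vee).
\end{equation}

By Kaledin \cite{Ka06}, $X$ has finitely many symplectic leaves, and they are smooth
locally closed subvarieties. Every closed Poisson subvariety is a union of leaves. The
map $\pi$ is an isomorphism over the open leaf $X^{reg}$, and
\begin{equation}\label{eq:semismall}
\dim\pi^{-1}(x)\le r\quad\text{if $x$ lies on a leaf of codimension $2r$.}
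\end{equation}

We need Namikawa's theory of deformations (\cite{Na11}, \cite{Na15}; see also
\cite[\S2]{BPW}). Put $\fP=H^2(Y,\C)$. There is a smooth $\C^*$-equivariant family
$Y_\fP\to\fP$ of symplectic varieties with central fiber $Y$, and $L$ extends to it. Its
affinization $X_\fP$ is flat over $\fP$, with central fiber $X$. The map $Y_\fP\to X_\fP$
is projective and fiberwise birational. It is an isomorphism over every non-zero
multiple of $\ell$. A finite group $W$ acts compatibly on $\fP$ and $X_\fP$.
The space $\fP$, the family $X_\fP$ and the group $W$ are the same for all conical
symplectic resolutions $Y'$ of $X$.

The projective crepant resolutions of $X_\fP$ are the $W$-twists of the families
$Y'_\fP$. They are isomorphic in codimension one, and their ample cones are the chambers
of a finite arrangement of linear hyperplanes in $H^2(Y,\R)$. So on one of them the
transform of $L^{-1}$ is ample. We call it $Y^-_\fP$. Its central fiber
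$\pi^-:Y^-\to X$ is a conical symplectic resolution.

\section{Quantizations and their modules}
\label{sec_quant}

A graded quantization of $Y$ is a $\C^*$-equivariant sheaf of flat complete
$\C[[h]]$-algebras deforming the Poisson sheaf $\OO_Y$, where $h$ has weight $m$. These
are classified by their periods $\la\in\fP$ (\cite{BK}, \cite[\S2.3]{Lo12}). We adjoin
$t=h^{1/m}$ and call the resulting sheaf $\Q_\la$, or just $\Q$. Thus $\Q/t\Q=\OO_Y$.
The algebra
\[
\DD_\la=H^0(Y,\Q_\la\ti)^{\C^*}
\]
is filtered, with $\gr\DD_\la=\RR$.

Modules are left modules unless we say otherwise, and \emph{torsion} means $t$-torsion.
Let $\Mod_\la$ be the category of equivariant $\Q_\la\ti$-modules of the form
$\M\ti$, where $\M$ is an equivariant coherent $\Q_\la$-module. These are the good modules of
\cite[\S4]{BPW}. The functor
\[
\Gamma:\Mod_\la\to\DD_\la\text{-mod},\qquad
\Gamma(\M\ti)=H^0(Y,\M\ti)^{\C^*},
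\]
takes values in finitely generated modules. It has the left adjoint
$\Loc=\Q_\la\ti\otimes_{\DD_\la}(\cdot)$. We use four known facts.

\begin{itemize}
\item[(Q1)] The opposite of $\Q_\la$ is $\Q_{-\la}$, with $h$ replaced by $-h$. For $\la=0$
this is realized over $\C[[h]]$ by a graded anti-involution which is the identity modulo $h$
\cite[\S2.3]{Lo12}.
\item[(Q2)] Each $L^k$ deforms to an invertible equivariant
$(\Q_{\la+k\ell},\Q_\la)$-bimodule $\cL^k$. It is unique already as a one-sided module
\cite[\S5.1]{BPW}. This fixes our sign convention for periods. We put
$\M(k)=\cL^k\otimes_{\Q_\la}\M$.
\item[(Q3)] The family $Y_\fP$ has a canonical graded quantization over $\C[\fP][[h]]$.
Its specialization at the point $h\la$ is the quantization with period $\la$. Its
algebra of global sections, as a deformation of $\OO(X_\fP)$, is independent of the
resolution of $X$, and the action of $W$ lifts to it (\cite[\S3]{BPW}, \cite[\S3]{Lo22}).
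So $Y_\fP$ and $Y^-_\fP$ induce the same quantization of $X_\fP$.
\item[(Q4)] Given $\la$, the functor $\Gamma$ is an equivalence at $\la+c\ell$ for all
large integers $c$ \cite[Cor.~5.17]{BPW}.
\end{itemize}

For $k\ge0$, let $\B_k$ be the $(\Q_\la,\Q_{\la+k\ell})$-bimodule deforming $L^{-k}$. Then
$\Hom(\B_k,\M)=H^0(Y,\M(k))$.

We will work locally on $X$, with the sheaf $\A=\pi_*\Q$. This is a flat deformation of
$\OO_X$. The following finiteness properties are standard; see \cite[Ch.~1]{KS} and
\cite[\S4]{BPW}. On an affine open set $X'$, coherent $\A$-modules correspond to finitely
generated modules over the noetherian ring $\A(X')$. If $\M$ is coherent over $\Q$, then
$R^i\pi_*\M$ is coherent over $\A$, with sections $H^i(\pi^{-1}X',\M)$ over $X'$. The sheaf
$\A\ti$ is flat over $\DD_\la$. For an equivariant coherent $\A$-module $N$, the sheaf
$N\ti$ is induced from the finitely generated $\DD_\la$-module $H^0(X,N\ti)^{\C^*}$.

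For a complex $C$ with coherent cohomology, put $\ovl C=C\otimes^L_{\C[[t]]}\C$. There are
exact sequences
\[
0\to H^i(C)/t\to H^i(\ovl C)\to\ker\bigl(t\,|\,H^{i+1}(C)\bigr)\to0 .
\]
So Nakayama's lemma gives, near any point,
\begin{equation}\label{eq:nak}
H^i(\ovl C)=0\ \Longrightarrow\ H^i(C)=0\text{ and $H^{i+1}(C)$ is torsion free.}
\end{equation}
In particular, $R^i\pi_*\M$ vanishes wherever the fibers of $\pi$ have dimension less
than $i$.

For a coherent $\A$-module $N$, let $\Ch N\subseteq X$ be the support of $N\ti$. If $N'$ is
$N$ modulo torsion, then $\Ch N$ is the support of the coherent $\OO_X$-module $N'/tN'$.
We write $\bD=R\mathcal Hom_\A(\,\cdot\,,\A)$.

\begin{lem}\label{lem:dual}
Let $\E$ be a locally free $\Q$-module of finite rank, with dual $\E^\vee$. Then the natural
map $R\pi_*\E^\vee\to\bD R\pi_*\E$ is an isomorphism.
\end{lem}
\begin{proof}
The map comes from the pairing of $\E$ with $\E^\vee$ and the equality $R\pi_*\Q=\A$. Modulo
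$t$ it is the isomorphism \eqref{eq:GD}. Apply \eqref{eq:nak} to its cone.
\end{proof}

\begin{lem}\label{lem:leaves}
$\Ch(R^i\pi_*\B_k)$ is a union of leaves.
\end{lem}
\begin{proof}
Let $f\in\RR$. Lift $f$ to global sections $a$ of $\Q_\la$ and $a'$ of $\Q_{\la+k\ell}$, both
defined over $\C[[h]]$. Then $\delta(v)=h^{-1}(av-va')$ is an operator on $\B_k$, and
$\delta(bv)=h^{-1}[a,b]v+b\delta(v)$. It acts on the quotient $N$ of $R^i\pi_*\B_k$ by its
torsion. On $N/tN$ it satisfies $\delta(gv)=\{f,g\}v+g\delta(v)$ for $g\in\RR$. So the
annihilator of $N/tN$ is a Poisson ideal.
\end{proof}

\section{The localization theorem}
\label{sec_thm}

\begin{thm}\label{thm:main}
Let $Y$ be any conical symplectic resolution, of dimension $2n$. Let
$\la\in H^2(Y,\C)$ and suppose $\re\la$ is nef. Then
\begin{itemize}
\item[(I)] $H^i(Y,\M\ti)=0$ for all $i>0$ and all coherent $\Q_\la$-modules $\M$. In particular,
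$\Gamma$ is exact and $\Gamma\circ\Loc$ is isomorphic to the identity.
\item[(II)] $\Gamma$ is an equivalence if and only if $\DD_\la$ has finite global dimension.
This is the case if $\re\la-n\,c_1(L)$ is nef for some ample globally generated line
bundle $L$.
\item[(III)] If $\re\la=0$, then $\DD_\la$ is a simple ring.
\end{itemize}
\end{thm}
\begin{proof}
We prepare the ground in \S\ref{sec_pos}--\ref{sec_flop}, and prove the three parts in
\S\ref{sec_I}--\ref{sec_III}.
\end{proof}

For $Y=T^*\mathbb P^1$, the algebra $\DD_\la$ with $\la\in\mathbb Z$ acts on $\OO(\la-1)$.
Exactness fails at $\la=-1$ since $H^1(\OO(-2))\ne0$. Equivalence fails at $\la=0$, and
simplicity fails at $\la=1$. So none of the hypotheses can be dropped.

\section{Subschemes of a fiber of $\pi$}
\label{sec_pos}

A coherent sheaf on $Y$ with complete support has a Chern character in cohomology with
that support. Its characteristic numbers may be computed on any smooth
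compactification.

\begin{prop}\label{prop:pos}
Suppose the fiber $F=\pi^{-1}(x)$ has dimension $r\ge1$. Let $Z\subset Y$ be a closed
subscheme of dimension $r$ which is supported in $F$. Then
\[
\int\ch_{2n-r+1}(\OO_Z)\,\ell^{\,r-1}>0 .
\]
\end{prop}

Since $c_1(Y)=0$, this number is $(r-1)!$ times the coefficient of $k^{r-1}$ in
$\chi(\OO_Z\otimes L^k)$. For a divisor on a surface it is $-Z^2/2$.

\begin{proof}
We may assume $L$ is very ample. Let $V\subseteq Y$ be the intersection of $r-1$ general
hyperplane sections. Then $V$ is smooth of pure dimension $e=2n-r+1$, no component of $V$
lies in the exceptional locus of $\pi$, and $V\cap F$ has dimension one. The hyperplanes
form a regular sequence on $\OO_Z$, and $C=Z\cap V$ is a one-dimensional scheme. So our
number is
\[
\delta=\int_V\ch_e(\OO_C).
\]

Choose a point $y\in C$ and a smooth projective compactification $\ovl V$ of $V$, and extend
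$L$ to $\ovl V$. Let $V_0$ be the component of $\ovl V$ through $y$. Choose
$f_1,\dots,f_e\in\RR$ whose differentials are generically independent on $V_0$. Choose an
effective very ample divisor $H$ on $V_0$ such that each $f_i$ is a section of $\OO(H)$.

Now spread out these data and reduce to an algebraically closed field of large
characteristic $p$. All the stated properties persist, and $\delta$ is unchanged. Fix $a>0$
so that $R^1\pi_*(L^a|_V)=0$, and choose a section $\sigma$ of $L^a$ on $V$ with
$\sigma(y)\ne0$.

For $q$ a power of $p$, let $C_q\subset V$ be defined by the $q$th powers of the local
equations of $C$. Then $\OO_{C_q}$ is the pullback of $\OO_C$ under a power of the Frobenius
map of $\ovl V$. That map is flat, so $\ch_i(\OO_{C_q})=q^i\ch_i(\OO_C)$. The Riemann--Roch
theorem gives
\begin{equation}\label{eq:frob}
\chi(\OO_{C_q}\otimes L^a)=\delta q^e+O(q^{e-1}).
\end{equation}

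The fiber of $V\to X$ over $x$ is a curve, so $R^1\pi_*$ is right exact on coherent sheaves on
$V$ near $x$. Hence $H^1(\OO_{C_q}\otimes L^a)=0$ for every $q$. Thus the left side of
\eqref{eq:frob} is the dimension of $H^0(\OO_{C_q}\otimes L^a)$.

Let $g$ be a non-zero polynomial in $e$ variables of degree at most $N$. Then
$g(f_1,\dots,f_e)$ is a non-zero section of $\OO(NH)$ on $V_0$. So its order of vanishing
at $y$ is at most $N\cdot H^e$. On the other hand, the ideal of $C_q$ lies in
$\mathfrak m_y^q$. Take $N=\lfloor(q-1)/H^e\rfloor$. Then the map
$g\mapsto g(f_1,\dots,f_e)\sigma$ into $H^0(\OO_{C_q}\otimes L^a)$ is injective. So the left side
of \eqref{eq:frob} is at least $\binom{N+e}{e}$. This grows like a positive multiple of $q^e$,
and therefore $\delta>0$.
\end{proof}

\section{Two-sided ideals and the Riemann--Roch theorem}
\label{sec_ideals}

We use the local Riemann--Roch theorem of Bressler, Nest and Tsygan in the following form.

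\begin{thm}[\cite{BNT}]\label{thm:BNT}
Let $M$ be a holomorphic symplectic manifold of complex dimension $2n$. Let $\mathbb A$ be a
deformation quantization of $\OO_M$ over $\C[[h]]$, with characteristic class $\theta$. Let
$\N$ be a coherent $\mathbb A$-module with no $h$-torsion and with support $T$. Then the class
\[
\ch(\N/h\N)\,\widehat A\,e^{\theta}\in H^*_T\bigl(M,\C((h))\bigr)
\]
has no component of degree greater than $2n$.
\end{thm}

Indeed, the theorem of \cite{BNT} identifies this class with the image, under the trace
density, of the Chern character of $\N[h^{-1}]$. That Chern character comes from negative
cyclic homology with supports in $T$. The trace density maps the negative cyclic complex to
$\prod_{j\ge0}\C((h))_M[2n-2j]$, so only the degrees $2n-2j$ occur. For constraints of this
kind on quantizable sheaves with smooth support, see \cite{BGKP} and \cite{Ba}.

All we need about $\widehat A$ is that it is a characteristic class of $M$ of the form
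$1+(\text{terms of degree}\ge4)$. The class $\theta$ is the curvature class of a Fedosov
connection, and the period of \cite{BK} is defined in the same way. Our form $\omega$ is exact.
So the quantization with period $\la$ has $\theta=c\la$, where $c$ is a constant that depends only
on conventions. The proof below will show that $c=-1$.

\begin{prop}\label{prop:ideal}
Let $X'\subseteq X$ be affine open, and let $I$ be a two-sided ideal of $A=\A(X')$. Suppose
$\Ch(A/I)$ lies in a single leaf $S\ne X^{reg}$. Then, on $\pi^{-1}X'$,
\begin{itemize}
\item[(i)] $\Q_\la\ti\cdot I=\Q_\la\ti$ if $-\re\la$ is nef;
\item[(ii)] $I\cdot\Q_\la\ti=\Q_\la\ti$ if $\re\la$ is nef.
\end{itemize}
\end{prop}

\begin{proof}
By (Q1) it is enough to prove (i). Let $\N=\Q/\J$ be the quotient of $\Q/\Q I$ by its torsion,
and suppose $\N\ne0$. Then $\N/t\N=\OO_Z$ for a non-empty subscheme $Z$, and
$\pi(Z)\subseteq S$ as sets. The left ideal $\J$ is stable under right multiplication by $A$.
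Hence it is stable under $h^{-1}[a,\cdot]$ for $a\in A$. So the Hamiltonian vector fields of
functions on $X'$ preserve $Z$.

Let $2r$ be the codimension of $S$, and put $d=n-r$. Pick $x\in\pi(Z)$ and put $F=\pi^{-1}(x)$.
We will cut $Z$ down to a subscheme supported in $F$, working in the complex topology.

Weinstein's splitting argument, which uses only Hamiltonian flows, applies to $X$ at $x$. It
gives a Stein neighborhood $U=B\times U_0$ of $x$, where $B$ is a polydisc with Darboux
coordinates $z_1,\dots,z_d,\zeta_1,\dots,\zeta_d$ centered at $x$, and $S\cap U=B\times\{x\}$.
The flows of these coordinates lift to $Y$, because $\pi$ is proper and Poisson, and they
preserve $Z$. So
\[
\pi^{-1}U=B\times Y_0,\qquad Z\cap\pi^{-1}U=B\times Z_0 .
\]
Here $Z_0$ is a non-empty analytic subspace supported in the projective variety $F$. By GAGA it is
a closed subscheme of $Y$. The $z_i$ and $\zeta_i$ form a regular sequence on $\OO_Z$.

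The sheaf $\Q$ is locally given by bidifferential star products, glued by differential operators.
So $\Q$, $\J$ and $\N$ have analytic versions on $\pi^{-1}U$. Put
$A^{an}=H^0(\pi^{-1}U,\Q^{an})$. Since $H^1(\pi^{-1}U,\OO)=0$, we have $A^{an}/tA^{an}=\OO(U)$.

We claim that $\J^{an}$ is stable under right multiplication by $A^{an}$. Let
$y\in\pi^{-1}U$, and let $\mathfrak m$ be the maximal ideal of the stalk $\Q_y^{an}$. A
holomorphic function on $U$ can be approximated to any order at $\pi(y)$ by regular functions
on $X'$. Doing this one power of $t$ at a time, we see that each element of $A^{an}$ is an
$\mathfrak m$-adic limit of elements of $A$. By Krull's theorem $\J^{an}_y$ is
$\mathfrak m$-adically closed. The claim follows.

Next we lift the $z_i$ to commuting elements $\hat z_i\in A^{an}$. Start with any lifts defined
over $\C[[h]]$. Suppose $[\hat z_i,\hat z_j]\equiv h^{k+1}c_{ij}$ modulo $h^{k+2}$, where
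$k\ge1$. By the Jacobi identity, $\sum c_{ij}\,d\zeta_i\wedge d\zeta_j$ is closed with respect to
the variables $\zeta$. The Poincar\'e lemma then gives corrections of order $h^k$ to the
$\hat z_i$ which remove the $c_{ij}$. We continue and pass to the limit.

Right multiplications by the $\hat z_i$ are commuting endomorphisms of $\N^{an}$. Modulo $t$ they
form a regular sequence. So $\N_1=\N^{an}/\sum\N^{an}\hat z_i$ is torsion free, and
$\N_1/t\N_1=\OO_{Z_1}$ where $Z_1=Z\cap\{z=0\}$. The Chern character of $\N_1/h\N_1$ is
$m\ch(\OO_{Z_1})$. By Theorem \ref{thm:BNT}, the class
$\ch(\OO_{Z_1})\widehat Ae^{c\la}$ vanishes in degrees above $2n$.

Multiply this class by the Chern character of the Koszul complex of $\zeta_1,\dots,\zeta_d$. The
latter is supported on $\{\zeta=0\}$ and has pure degree $2d$. We find that
$\ch(\OO_{Z_0})\widehat Ae^{c\la}\in H^*_F(Y,\C)$ vanishes in degrees above $2n+2d=4n-2r$. But
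$H^j_F(Y,\C)=H_{4n-j}(F,\C)$ is zero for $j<4n-2r$, by \eqref{eq:semismall}. Hence
\begin{equation}\label{eq:pure}
\ch(\OO_{Z_0})\,\widehat A\,e^{c\la}=[Z_0],
\end{equation}
where $[Z_0]$ is the effective cycle given by the $r$-dimensional components of $Z_0$ with their
multiplicities. The Hilbert polynomial of $Z_0$ is not zero, so $\ch(\OO_{Z_0})\ne0$. Therefore
$[Z_0]\ne0$, and $Z_0$ and $F$ both have dimension $r$.

To find $c$, we run the same argument for $\N_1(1)$, whose period is $\la+\ell$. This multiplies
the left side of \eqref{eq:pure} by $e^{(1+c)\ell}$ and leaves the right side alone. Since
$\ell\cdot[Z_0]\ne0$, we get $c=-1$.

Now \eqref{eq:pure} gives $\ch_{2n-r+1}(\OO_{Z_0})=\la\cdot[Z_0]$. By Proposition \ref{prop:pos},
$\la\cdot\ell^{\,r-1}\cdot[Z_0]$ is a positive real number. But a positive multiple of
$\ell^{\,r-1}\cdot[Z_0]$ is the class of an effective complete curve, and $-\re\la$ is nef. This is a
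contradiction.
\end{proof}

\section{The opposite resolution and the cohomology of $\B_k$}
\label{sec_flop}

In this section $\la$ is arbitrary. We fix $k\ge0$ and write $\B=\B_k$. Put
\begin{equation}\label{eq:Sigma}
\Sigma=\bigcup_{i>0}\Ch(R^i\pi_*\B).
\end{equation}
By Lemma \ref{lem:leaves} this closed set is a union of leaves. It does not meet $X^{reg}$.

\begin{prop}\label{prop:top}
Let $S$ be a leaf of codimension $2r$ whose closure is an irreducible component of $\Sigma$. Then
$S\subseteq\Ch(R^r\pi_*\B)$.
\end{prop}

For the proof, we restrict $Y_\fP$, $Y^-_\fP$ and $X_\fP$ to the line $\{u\ell\,|\,u\in\C\}$.
We obtain
\[
\wt Y\xrightarrow{\ \wt\pi\ }\wt X\xleftarrow{\ \wt\pi^-\ }\wt Y^- .
\]
The varieties $\wt Y$ and $\wt Y^-$ are smooth with trivial canonical bundle. The variety $\wt X$ is
affine, normal and Cohen--Macaulay. Both maps are isomorphisms over
$\Omega=\wt X\smallsetminus X^{sing}$. The complement of $\Omega$ has codimension at least $3$ in
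$\wt X$, and at least $2$ in $\wt Y$ and in $\wt Y^-$. Let $\wt L$ be the extension of $L$ to
$\wt Y$. Let $\wt P$ be the line bundle on $\wt Y^-$ which agrees with $\wt L^{-k}$ on $\Omega$, and let
$P$ be its restriction to $Y^-$. By our choice of $Y^-_\fP$, the bundle $\wt P$ is nef. So it has no
higher cohomology.

Specializing the quantizations in (Q3) at $u\ell+h\la$, and adjoining $t$, we get quantizations
$\wt\Q$ of $\wt Y$ and $\wt\Q^-$ of $\wt Y^-$. They agree on $\Omega$. The function $u$ is central, and
$\wt\Q/(u-ch)=\Q_{\la+c\ell}$ for $c\in\C$. Since $H^1(\OO)$ and $H^2(\OO)$ vanish on $\wt Y$ and
$\wt Y^-$, the bundles $\wt L^{-k}$ and $\wt P$ deform to equivariant locally free modules $\wt\B$ and
$\wt\B^-$. By the uniqueness in (Q2), $\wt\B/(u-ch)$ is the module $\B_k$ for the period $\la+c\ell$.

Put $M^i=R^i\wt\pi_*\wt\B$. We have exact sequences
\begin{equation}\label{eq:u}
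0\to M^i/uM^i\to R^i\pi_*\B\to\ker(u\,|\,M^{i+1})\to0 .
\end{equation}

\begin{lem}\label{lem:E}
The submodule $E=M^0/uM^0$ of $\pi_*\B$ satisfies $\ovl E\simeq R\pi^-_*P$.
\end{lem}
\begin{proof}
We have $H^1(\Omega,\OO)=0$, because $\wt X$ is affine and Cohen--Macaulay and we have removed a set of
codimension at least $3$. So the two deformations $\wt\B|_\Omega$ and $\wt\B^-|_\Omega$ of the same
line bundle are isomorphic. Sections of $\wt\B$ and of $\wt\B^-$ extend uniquely across subsets of
codimension $2$, as one checks modulo each power of $t$. Hence $M^0\simeq\wt\pi^-_*\wt\B^-$.

Since $\wt P$ has no higher cohomology, \eqref{eq:nak} gives $M^0\simeq R\wt\pi^-_*\wt\B^-$. Now take the
derived reduction modulo $u$ and $t$, noting that $u$ is injective on $M^0$.
\end{proof}

\begin{lem}\label{lem:poly}
For $i>0$, some non-zero polynomial in $s=u/h$ kills $M^i\ti$.
\end{lem}
\begin{proof}
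Let $\mu=\la+c\ell$, where $c$ is a large integer, and let $\cL^k$ be the
$(\Q_{\mu+k\ell},\Q_\mu)$-bimodule from (Q2). By (Q4), $\Gamma$ is an equivalence at $\mu$ and at
$\mu+k\ell$. Tensoring with $\cL^k$ is also an equivalence. So $\Gamma(\cL^k\ti)$ is a projective
$\DD_{\mu+k\ell}$-module. Moreover $\cL^k$ has no higher cohomology, by \eqref{eq:nak}. The dual of $\cL^k$
is $\wt\B/(u-ch)$. By Lemma \ref{lem:dual}, its higher cohomology is therefore torsion.

Put $H=H^i(\wt Y,\wt\B\ti)^{\C^*}$. We have just shown that $H/(s-c)H=0$ for all large integers $c$. Now
$H$ is finitely generated over $H^0(\wt Y,\wt\Q\ti)^{\C^*}$. This $\C[s]$-algebra has a filtration, with
$\C[s]$ in degree zero, whose associated graded algebra is commutative and finitely generated. So by
generic freeness, $H$ becomes a free module after we invert one non-zero element of $\C[s]$. Its rank
must be zero. Since $s$ is central and $H$ is finitely generated, a non-zero polynomial in $s$ kills $H$.
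Finally, $H$ generates $M^i\ti$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:top}]
Let $i>0$. By Lemma \ref{lem:poly}, $M^i\ti$ is the direct sum of a subsheaf on which $u$ is nilpotent and
a subsheaf on which $u$ is invertible. Let $\Sigma_i$ be the support of the first. Then
\begin{equation}\label{eq:kercoker}
\Ch(M^i/uM^i)=\Sigma_i=\Ch\bigl(\ker(u\,|\,M^i)\bigr).
\end{equation}
So \eqref{eq:u} gives $\Sigma=\bigcup_{i>0}\Sigma_i$.

Let $K$ be the cone of $E\to R\pi_*\B$. Then $H^0(K)=\ker(u\,|\,M^1)$, and $H^i(K)=R^i\pi_*\B$ for $i>0$.
Thus $\Ch H^i(K)\subseteq\Sigma$ for all $i$. From now on we work near the generic point $\eta$ of $S$.

By \eqref{eq:GD} and Lemma \ref{lem:E}, the reductions of $\bD R\pi_*\B$ and $\bD E$ modulo $t$ are
$R\pi_*L^k$ and $R\pi^-_*P^{-1}$. By \eqref{eq:semismall} for $Y$ and for $Y^-$, both vanish in degrees
above $r$. By \eqref{eq:nak}, so do $\bD R\pi_*\B$ and $\bD E$. The triangle
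$\bD K\to\bD R\pi_*\B\to\bD E$ now gives
\begin{equation}\label{eq:DK}
H^j(\bD K)=0\quad\text{for } j>r+1 .
\end{equation}

Let $N$ be a torsion free coherent $\A$-module with $\Ch N\subseteq\Sigma$. The stalk of $N/tN$ has finite
length over $\OO_{X,\eta}$, which is a Gorenstein local ring of dimension $2r$. So near $\eta$ the complex
$\ovl{\bD N}$ sits in degree $2r$ only, and it is non-zero at $\eta$ if $\eta\in\Ch N$. By \eqref{eq:nak},
$\bD N$ is a torsion free module placed in degree $2r$, and it is non-zero at $\eta$ if $\eta\in\Ch N$.

We apply this to the modules $H^i(K)$ modulo torsion. After inverting $t$, the spectral sequence for $\bD K$
degenerates. So $\eta\in\Ch H^i(K)$ implies $H^{2r-i}(\bD K)\ne0$ at $\eta$. By \eqref{eq:DK},
\begin{equation}\label{eq:low}
\eta\in\Ch H^i(K)\ \Longrightarrow\ i\ge r-1 .
\end{equation}

Choose $i>0$ with $\eta\in\Sigma_i$. The sheaf $\ker(u\,|\,M^i)$ is a quotient of $H^{i-1}(K)$. So
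\eqref{eq:kercoker} and \eqref{eq:low} give $i\ge r$. The sheaf $M^i/uM^i$ lies in $R^i\pi_*\B$, so
$\eta\in\Ch(R^i\pi_*\B)$. By \eqref{eq:semismall} this forces $i\le r$. Hence $i=r$.
\end{proof}

\section{Proof of (I) in Theorem \ref{thm:main}}
\label{sec_I}

Assume $\re\la$ is nef. We first treat the modules $\B=\B_k$. We must show that the set $\Sigma$ in
\eqref{eq:Sigma} is empty.

Suppose not, and choose $S$ and $r$ as in Proposition \ref{prop:top}. Choose an affine open set $X'$ which
meets $S$, such that $\Sigma\cap X'=S\cap X'$ and the fibers of $\pi$ over $X'$ have dimension at most $r$.
Put $Y'=\pi^{-1}X'$ and $A=\A(X')$. Let $N$ be $H^r(Y',\B)$ modulo torsion. Proposition \ref{prop:top} says
that $N\ne0$.

Let $I\subset A$ be the annihilator of $N$. Now $\B$ is also a coherent \emph{right} module over
$\Q'=\Q_{\la+k\ell}$. So $N$ has finitely many generators $v_1,\dots,v_p$ as a right
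$H^0(Y',\Q')$-module. The map $a\mapsto(av_1,\dots,av_p)$ embeds $A/I$ into $N^{\oplus p}$. Hence
$\Ch(A/I)\subseteq S$, and Proposition \ref{prop:ideal}(ii) gives $I\cdot\Q\ti=\Q\ti$ on $Y'$.

Let $a_1,\dots,a_q$ generate $I$ as a right ideal. Consider
\[
\B^{\oplus q}\to\B,\qquad(b_1,\dots,b_q)\mapsto\textstyle\sum a_jb_j .
\]
This is a map of coherent right $\Q'$-modules on $Y'$. We have just shown that its cokernel is torsion. The
functor $H^r(Y',\cdot)$ is right exact on such modules, because $H^{r+1}$ vanishes. So
$N\ti=\sum a_jN\ti$. But each $a_j$ kills $N$. This contradiction proves that $\Sigma$ is empty.

Now let $\M$ be any coherent $\Q$-module. We may assume it is torsion free. For large $k$, the sheaf
$(\M/t\M)\otimes L^k$ is generated by finitely many sections and has no higher cohomology. By \eqref{eq:nak}
these sections lift to $\M(k)$. They give an exact sequence
\begin{equation}\label{eq:gen}
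0\to\M'\to\B_k^{\oplus p}\to\M\to0 .
\end{equation}
Hence $H^i(Y,\M\ti)\simeq H^{i+1}(Y,\M'\ti)$ for $i>0$. Coherent modules have no cohomology above degree $n$.
So descending induction on $i$ gives the vanishing in (I).

It follows that $\Gamma$ is exact. The unit $\mathrm{id}\to\Gamma\circ\Loc$ is then a map of right exact
functors which is an isomorphism on free modules. So it is an isomorphism. This proves (I).

\section{Proof of (II) in Theorem \ref{thm:main}}
\label{sec_II}

By (I), $\Gamma$ kills the kernel and cokernel of the counit $\Loc\circ\,\Gamma\to\mathrm{id}$. So $\Gamma$ is an
equivalence if and only if it kills no non-zero object. Put $\W=\Q\ti$ and $R=H^0(Y,\W)$.

Suppose $\Gamma$ is an equivalence. It is well known that $\DD_\la$ then has finite global dimension, and we recall
why. Locally, objects of $\Mod_\la$ have projective dimension at most $2n+1$ over $\W$. So Ext groups between them,
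as sheaves of $\W$-modules, vanish above degree $4n+1$. Apply the exact functor $\Loc$ to a resolution by free
modules of finite rank. By (I) and dimension shifting, the $(4n+1)$st syzygy is a direct summand of a free
$\W$-module. The weight zero component of a splitting is an equivariant splitting. Applying $\Gamma$, we see that
the original syzygy is projective.

Conversely, suppose $\DD_\la$ has finite global dimension. We use the Calabi--Yau splitting argument that is familiar
from work on derived equivalences; compare \cite{Ka08} and \cite{MN14}. The $R$-module
$G=H^0(Y,\B_k\ti)$ is obtained from $\Gamma(\B_k\ti)$ by flat base change. So it has a finite resolution by finitely
generated projective modules. It is non-zero because $\pi$ is birational. Form the triangle
\begin{equation}\label{eq:triangle}
\W\otimes^L_RG\to\B_k\ti\to C .
\end{equation}
By (I), $R\Gamma(Y,C)=0$. The natural map
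\[
\RHom_\W(\E,\W)\to\RHom_R\bigl(R\Gamma(Y,\E),R\bigr)
\]
is an isomorphism for $\E=\W$ and, by Lemma \ref{lem:dual}, for $\E=\B_k\ti$. So it is an isomorphism for $\E=C$,
and $\RHom_\W(C,\W)=0$. The first term of \eqref{eq:triangle} is a bounded complex of summands of free
$\W$-modules of finite rank. Hence the connecting map vanishes, and the triangle splits.

The endomorphism ring of $\B_k\ti$ is opposite to $H^0(Y,\Q_{\la+k\ell}\ti)$, which is a domain. Since $G\ne0$, we
conclude that $C=0$. Thus $\B_k\ti$ is generated by its global sections. By \eqref{eq:gen}, the same holds for every
object of $\Mod_\la$. The global sections of such an object are generated by the invariant ones. So $\Gamma$ kills no
non-zero object.

Finally, suppose $L$ is globally generated and $\re\la-n\ell$ is nef. Assume $\M$ is a non-zero torsion free
equivariant coherent module with $\Gamma(\M\ti)=0$. Then $H^0(Y,\M)=0$.

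Sections of $L$ lift to sections of $\cL=\cL^1$. So near any point of $Y$, some global section $b$ freely generates
$\cL$ as a right module. If $v$ is a global section of $\M(-1)$, then $b\otimes v\in H^0(Y,\M)$ vanishes, and so $v$
vanishes near that point. By induction, $H^0(Y,\M(-j))=0$ for all $j\ge0$. Applying (I) at the periods $\la-j\ell$, we
find that $R^i\pi_*\M(-j)$ is torsion for all $i$ and all $0\le j\le n$.

Put $\mathcal F=\M/t\M$, and let $\xi$ be the generic point of a component of $\pi(\operatorname{supp}\mathcal F)$.
The function
\[
\chi(j)=\sum_i(-1)^i\operatorname{length}\bigl(R^i\pi_*(\mathcal F\otimes L^j)\bigr)_\xi
\]
is a polynomial of degree at most $n$, by \eqref{eq:semismall}. It is positive for large $j$. For $-n\le j\le0$, the
torsion modules $R^i\pi_*\M(j)$ have finite length at $\xi$. So the kernel and cokernel of $t$ on each of them have
equal length there, and $\chi(j)=0$. This gives $n+1$ roots, which is impossible. The proof of (II) is complete.

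\section{Proof of (III) in Theorem \ref{thm:main}}
\label{sec_III}

Let $\re\la=0$, so that both $\re\la$ and $-\re\la$ are nef. Suppose $J$ is a two-sided ideal of $\DD_\la$ with
$0\ne J\ne\DD_\la$. Then $\gr J$ is a non-zero proper Poisson ideal of $\RR$. Its zero set $V$ is a non-empty union of
leaves, and $V$ does not meet $X^{reg}$.

The Rees ideal of $J$ generates a coherent sheaf of two-sided ideals $\mathcal I\subset\A$, with
$\Ch(\A/\mathcal I)=V$. Choose an affine open set $X'$ such that $V\cap X'$ is non-empty and lies in one leaf. By
Proposition \ref{prop:ideal}(i), the sheaf $(\Q/\Q\mathcal I)\ti$ vanishes on $\pi^{-1}X'$.

On the other hand, $\Q/\Q\mathcal I$ is the cokernel of a map $\Q^{\oplus p}\to\Q$ given by generators of
$\mathcal I$. By (I), the functor $\pi_*$ is exact on coherent modules once $t$ is inverted. Hence
\[
\pi_*(\Q/\Q\mathcal I)\ti=(\A/\mathcal I)\ti ,
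\]
and the right side does not vanish on $X'$. This contradiction proves (III), and with it Theorem \ref{thm:main}.

\section{Consequences for quantizations of $\RR$}
\label{sec_cor}

If we are free to choose the resolution, the hypothesis that $\re\la$ is nef is no restriction.

\begin{cor}\label{cor:all}
Let $\DD$ be any filtered quantization of $\RR$. Then there are a conical symplectic resolution $Y'$ of $X$ and a
graded quantization of $Y'$, with algebra of global sections $\DD$, for which $\Gamma$ is exact. If $\DD$ has finite
global dimension, then this functor is an equivalence.
\end{cor}
\begin{proof}
By \cite[Thm.~3.4]{Lo22}, $\DD\simeq\DD_\la$ for some $\la\in\fP$. By (Q3), this algebra does not change if we replace
$\la$ by $w\la$ with $w\in W$, or $Y$ by another resolution. By \S\ref{sec_res}, we can choose $w$ and $Y'$ so that
$\re w\la$ is nef on $Y'$. Now apply (I) and (II).
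\end{proof}

For example, let $H_c$ be the symplectic reflection algebra of the wreath product of $S_n$ with any finite subgroup of
$SL_2(\C)$. The spherical subalgebra $eH_ce$ quantizes a cone that is resolved by quiver varieties \cite{Lo12}. If
$H_ceH_c=H_c$, then $eH_ce$ is Morita equivalent to $H_c$ and so has finite global dimension. Thus for every such $c$,
the category of finitely generated $H_c$-modules is equivalent to a category $\Mod_\la$ on one of the resolutions.

We finish in the language of \cite{Br}. A graded star product on $\RR$ is an associative product
$\phi\star\psi=\sum_jC_j(\phi,\psi)h^j$ on $\RR[h]$ which quantizes the Poisson bracket, where $C_j$ has degree $-jm$.
It has \emph{parity} if $C_j(\phi,\psi)=(-1)^jC_j(\psi,\phi)$.

\begin{cor}\label{cor:star}
For every conical symplectic resolution $Y$, the algebra $\RR$ has a graded star product with parity whose
specialization at $h=1$ is a simple ring.
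\end{cor}
\begin{proof}
Let $\beta$ be the anti-involution in (Q1). Choose a graded linear lifting $\mathbf q$ of $\RR$ to global sections of the
quantization with period $0$, defined over $\C[[h]]$. Following \cite{Br}, we replace $\mathbf q$ by
$\frac12(\mathbf q+\beta\mathbf q)$. Define the $C_j$ by
$\mathbf q(\phi)\mathbf q(\psi)=\sum_jh^j\mathbf q(C_j(\phi,\psi))$. Applying $\beta$ to this equation gives parity.
The specialization at $h=1$ is $\DD_0$, which is simple by (III).
\end{proof}

\begin{remark}
Let $\re\la=0$, and let $T$ be a non-zero trace on $\DD_\la$, possibly twisted by an automorphism. The kernel of the
bilinear form $T(ab)$ is a two-sided ideal \cite[\S3.1]{ES}. By (III) it is zero. To build a short star product from $T$,
as in \cite{Br} and \cite{ES}, one needs the stronger property that this form is non-degenerate on each term of the
filtration. Our methods do not give that.
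\end{remark}

\end{document}
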